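# Counting and Effective Approximation in the First Galois Cohomology of Solvable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite solvable group $G$ and every number field $K$, we prove that the number of $G$-extensions of $K$ with product of ramified primes at most $X$ is $\gg X(\log X)^{b-1}$, the order predicted by the Malle–Bhargava principle. The result holds for $H^1(K,T)$ with $T$ any finite solvable group with Galois action, and it allows non-periodic local conditions. The proof also solves the Grunwald problem for solvable groups with polynomial bounds and boundedly many auxiliary primes. Under GRH and the $\ell$-torsion conjecture, it gives Malle's exponent in the discriminant ordering for all solvable permutation groups.

## 1. Introduction

Let $K$ be a number field and $T$ a nontrivial finite group on which $G_K$ acts. The classes in $H^1(K,T)$ describe the solutions of an embedding problem with kernel $T$. Write $|p|$ for the norm of a prime and $\operatorname{ram}(f)$ for the product of $|p|$ over the primes at which $f$ ramifies. Given a family $\mathcal L=(L_p)$ of subsets $L_p\subseteq H^1(K_p,T)$, put
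$$H^1_{\mathcal L}(K,T;X)=\{f\in H^1(K,T):\operatorname{res}_pf\in L_p\text{ for all places }p,\ \operatorname{ram}(f)\le X\}.$$
Call $\mathcal L$ **viable** if this set is nonempty for some $X$. The Malle–Bhargava principle predicts its size from the Euler product
$$\prod_p(1+m_p|p|^{-s}),\qquad m_p=\sum_{f\in L_p\text{ ramified}}\frac1{|\operatorname{Aut}f|},$$
where $\operatorname{Aut}f\le T$ is the stabilizer of a cocycle representing $f$. For abelian $T$, Alberts and O'Dorney confirmed this by Poisson summation, extending [A21]. In our ordering their result reads as follows.

**Theorem** ([AO]). *Suppose that $T$ is abelian, that $\mathcal L$ is Frobenian and viable, and that almost every $L_p$ is a union of cosets of $H^1_{ur}(K_p,T)$ including the trivial one. If $m_p$ has mean value $b>0$, then $|H^1_{\mathcal L}(K,T;X)|\sim cX(\log X)^{b-1}$ with $c>0$.*

One cannot reach solvable groups by iterating this theorem. Whether a class lifts locally to the next layer of the group depends on its Frobenius elements at ramified primes. This is the non-periodic case left open in [AO, §5]. There is also a global obstruction to lifting, which varies with the class. We deal with both problems and obtain the predicted lower bound for every solvable $T$.

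Fix a finite Galois extension $F_0/K$ over which the action on $T$ is trivial. Let $S_0$ consist of the places that are archimedean, divide $|T|$, or ramify in $F_0$. Call $f$ **surjective** if it maps $G_{F_0}$ onto $T$. A local homomorphism is of **Scholz type** if its image is cyclic and equal to the image of inertia.

**Theorem 1.1.** *Let $T$ be solvable. Suppose that*

*(a) $L_p\supseteq H^1_{ur}(K_p,T)$ for almost all $p$;*

*(b) $L_p$ contains all homomorphisms of Scholz type, for almost all $p$ split completely in $F_0$;*

*(c) $\mathcal L$ is viable.*

*Then, for large $X$,*
$$\#\{f\in H^1_{\mathcal L}(K,T;X)\text{ surjective}\}\gg\frac X{\log X}\prod_{|p|\le X}\Big(1+\frac{m_p}{|p|}\Big).$$

There is no Frobenian or periodicity hypothesis. Let $b(K,T)$ be the number of orbits of $G_K$ on the nontrivial conjugacy classes of $T$, under $g\cdot[\tau]=[g(\tau)^{1/\chi(g)}]$ with $\chi$ the cyclotomic character.

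**Corollary 1.2.**

*(i) For every nontrivial finite solvable group $G$, the number of $G$-extensions of $K$ with $\operatorname{ram}\le X$ is $\gg X(\log X)^{b(K,G)-1}$.*

*(ii) Let $T\neq1$ be a solvable normal subgroup of a finite group $G$. Let $\pi:G_K\to G$ surject onto $G/T$, and let $G_K$ act on $T$ by conjugation through $\pi$. Then the number of surjections $G_K\to G$ congruent to $\pi$ modulo $T$ with $\operatorname{ram}\le X$ is $\gg X(\log X)^{b(K,T)-1}$.*

Part (i) has the order conjectured by Loughran and Santens [LS] outside a thin set. Extensions with a cyclotomic subfield can be more numerous [KP, JW]. Part (ii) covers these families, and its proof gives the lower bound in J. Wang's refined conjecture [JW] for solvable groups in this ordering. Asymptotics are known for particular nonabelian groups, such as $S_3$ over $\mathbb Q$ [ST]. For a general solvable group, the best earlier bound that we know combines Shafarevich's theorem with the abelian case. Its power of $\log X$ sees only the classes in one abelian normal subgroup. We do not prove a matching upper bound, which would contain open problems on the average size of torsion in class groups.

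Our second result is an analogue of Linnik's theorem for the Grunwald problem. For a finite set of places $S$, put $Q(S)=D_K\prod_{v\in S,\ v\nmid\infty}|v|$, where $D_K$ is the absolute discriminant.

**Theorem 1.3.** *Let $T$ be solvable, let $S\supseteq S_0$ be finite, and let $f_v\in H^1(K_v,T)$ be given for $v\in S$. Suppose that some global class restricts to $f_v$ for the places $v\in S_0$; this holds, for example, if these $f_v$ are trivial.*

*Then some surjective $f\in H^1(K,T)$ restricts to $f_v$ for all $v\in S$ and is ramified at no more than $k_0$ primes outside $S$, each of norm at most $Q(S)^{C}$. Here $k_0$ depends only on $|T|$ and $[F_0:K]$, and $C$ depends only on $|T|$ and $[F_0:\mathbb Q]$.*

In particular, every solvable $G$ is the group of a tame extension of $K$ whose discriminant is polynomial in $D_K$ and whose number of ramified primes is bounded in terms of $|G|$ alone.

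Without the bounds, Theorem 1.3 follows from Demeio's recent solution of the Grunwald problem for solvable groups [D] together with [LA]. Earlier cases are due to Neukirch [N] and Harpaz–Wittenberg [HW]. Effective versions were known for abelian groups [SW] and for regular Galois groups [Mo]. Our proof uses none of these results, nor Shafarevich's theorem.

For transitive $G\subseteq S_m$, let $a(G)$ be the least value of $m-\#\{\text{cycles of }g\}$ for $1\ne g\in G$. The $\ell$-torsion conjecture asserts that $|\mathrm{Cl}_F[\ell]|\ll_{\ell,[F:\mathbb Q],\varepsilon}D_F^\varepsilon$.

**Theorem 1.4.** *Assume GRH for Dedekind zeta functions and the $\ell$-torsion conjecture. For every nontrivial solvable transitive $G\subseteq S_m$, the number of degree $m$ extensions of $K$ with group $G$ and discriminant of norm at most $X$ is $X^{1/a(G)+o(1)}$.*

The upper bound is due to Alberts [A20]; we supply the lower bound.

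The proofs fix all local behavior at small primes and then climb the derived series, using boundedly many large auxiliary primes of Scholz type at each step. We detect the obstruction to continuing by Fourier analysis. Each Fourier coefficient is the mean of an arithmetic Chern–Simons invariant in the sense of [Ki]. We show that it is either negligible or essentially nonnegative.

Several ideas are borrowed. Demeio [D] computes a triple variation of the obstruction in terms of Rédei symbols, and uses a principle of Smith [Sm] to find one fiber on which it vanishes. We need a positive proportion of fibers, uniformly in the local conditions and the class groups involved, so we must also treat the bilinear and linear variations. Our character sum estimates are modeled on [DK, FK] and on the trilinear large sieve of [KS].

## 2. Duality and local data

### 2.1 Cochains

Cochains are continuous and normalized. Let $\mu$ be the group of roots of unity, written additively and identified with $\mathbb Q/\mathbb Z$ as an abstract group. Put $e(x)=\exp(2\pi ix)$ and $M^*=\operatorname{Hom}(M,\mu)$. An equivariant $\mu$-valued form is called **invariant**. A **primitive** of $\omega$ is a cochain $b$ with $db=\omega$. The sign $\equiv$ means equality up to coboundaries.

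For a 2-cochain $b$ on a finite abelian group $V$ acting trivially on $\mu_m$, put $b^-(x,y)=b(x,y)-b(y,x)$. If $b$ is a cocycle, then $b^-$ is an alternating form depending only on its class, and every alternating form arises. If moreover $b^-=0$ and $m'V=0$, then $b$ is a coboundary with values in $\mu_{mm'}$.

Let $g$ be an element of a group $W$, and write $x^g=g^{-1}xg$. Its action $c_g$ on cochains satisfies $c_g-1=dP_g+P_gd$, where
$$(P_gb)(x_1,\dots,x_{r-1})=\sum_{j=0}^{r-1}(-1)^jb(x_1,\dots,x_j,g,x_{j+1}^g,\dots,x_{r-1}^g).$$
So if $g$ acts trivially on the coefficients and $y$ is a homomorphism into $W$, then
$$(y^g)^*\xi\equiv y^*\xi+y^*P_gd\xi.\tag{2.1}$$

Let $V\trianglelefteq W$ be abelian and act trivially on $\mu_m$. Call $\omega\in Z^3(W,\mu_m)$ **linear along $V$** if it depends on its last two arguments only modulo $V$. In that case $\langle a,\alpha(g',g'')\rangle=\omega(a,g',g'')$ defines $\alpha\in Z^2(W/V,V^*)$. The cocycle identity gives, for $a\in V$,
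$$\omega(ag,g',g'')=\omega(g,g',g'')+\langle a,g\alpha(g',g'')\rangle,\qquad P_a\omega=a\cup\alpha.\tag{2.2}$$

For any $\omega\in Z^3(W,\mu_m)$, the rule $g*\eta=c_g\eta-P_g\omega$ makes $W$ act on the primitives of $\omega|_V$ modulo coboundaries. Linear cocycles form the second step of the Hochschild–Serre filtration [HS]. The descriptions of $E_2^{1,2}$ and $E_2^{0,2}$ therefore give the following.

- **(HS1)** If $\omega|_V$ has a primitive fixed by $W$ up to coboundaries, then $\omega$ is cohomologous to a linear cocycle.
- **(HS2)** Every invariant class in $H^2(V,\mu_m)$ is the restriction of a 2-cochain on $W$ with linear coboundary.

### 2.2 Poitou–Tate duality

For each place $v$ in use we fix a decomposition group $G_v\subset G_K$. If $v$ is finite, we also fix a Frobenius element $\mathrm{Fr}_v$ and a generator $t_v$ of tame inertia, normalized by our identification of $\mu$.

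Let $W$ be finite, $b\in Z^2(W,\mu_m)$ and $v\nmid m$. Let $y:G_v\to W$ be tame and compatible with the actions on $\mu_m$, and put $\tau=y(t_v)$, $\sigma=y(\mathrm{Fr}_v)$. The invariant of $y^*b$ is given by its residue. This is read off from $\tilde\sigma\tilde\tau\tilde\sigma^{-1}\tilde\tau^{-|v|}$, for lifts $\tilde\sigma,\tilde\tau$ to the extension defined by $b$. Hence it depends only on $\sigma$, $\tau$ and $|v|\bmod m|W|$. With the appropriate sign in the normalization of $t_v$,
$$\operatorname{inv}_v(y^*b)=b^-(\tau,\sigma)\qquad\text{if }|v|\equiv1\pmod{m\operatorname{ord}\tau}.\tag{2.3}$$

Let $\Sigma$ be a finite set of places containing those dividing $m\infty$. Let $G_\Sigma$ be the Galois group of the maximal extension unramified outside $\Sigma$. Every $\omega\in Z^3(G_\Sigma,\mu_m)$ has a primitive $c$ with values in the $\Sigma$-units of that extension [Mi, I.4.18]. Given primitives $b_v$ of $\omega|_{G_v}$ for $v\in\Sigma$, set
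$$\operatorname{Inv}(\omega;b_v)=\sum_{v\in\Sigma}\operatorname{inv}_v(b_v-c).$$
By reciprocity this is independent of $c$, and it is additive. It is unchanged if we enlarge $\Sigma$ and use unramified primitives at the new places. Also $\operatorname{Inv}(d\xi;b_v)=\sum_v\operatorname{inv}_v(b_v-\xi)$.

Let $M$ be a finite $G_\Sigma$-module killed by $m$. A **framed cocycle** is a cocycle $x\in Z^i(G_\Sigma,M)$ together with primitives $x_v$ of $x|_{G_v}$ for $v\in\Sigma$. For $\alpha\in Z^{3-i}(G_\Sigma,M^*)$, put $[x,\alpha]=\operatorname{Inv}(x\cup\alpha;x_v\cup\alpha)$. If $x$ is any 1-cocycle and $\alpha=d\zeta$, then
$$\operatorname{Inv}(x\cup\alpha;b_v)=\sum_v\operatorname{inv}_v(b_v+x\cup\zeta).\tag{2.4}$$
In this sum, a place with $dx_v=x$ and $b_v=x_v\cup\alpha$ contributes zero.

**Lemma 2.1.**

*(a) If $\alpha\in Z^2(G_\Sigma,M^*)$ is orthogonal to all framed 1-cocycles, then it is a coboundary.*

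*(b) Let $x$ be a framed 2-cocycle and $a_1,\dots,a_k\in M$. Let $p_i\notin\Sigma$ be distinct primes whose decomposition groups act trivially on $M$ and $\mu_{m^2}$, with $x|_{G_{p_i}}=0$. Consider cochains $w$ unramified outside $\Sigma\cup\{p_i\}$, together with elements $h_v\in M$, such that*
$$dw=x,\qquad w(t_{p_i})=a_i,\qquad w|_{G_v}=x_v+dh_v\quad(v\in\Sigma).$$
*Such $(w,(h_v))$ exist if and only if*
$$[x,\zeta]+\sum_i\langle a_i,\zeta(\mathrm{Fr}_{p_i})\rangle=0\quad\text{for all }\zeta\in H^1(G_\Sigma,M^*).\tag{2.5}$$
*Their number is then independent of the $p_i$ and is at least $|H^1(G_\Sigma,M^*)|$.*

*Proof.* On locally trivial classes, $[\ ,\ ]$ is Tate's perfect pairing between the Shafarevich–Tate groups in degrees one and two [Mi, I.4].

For (a), taking $x=0$ with arbitrary framings shows by local duality that $\alpha$ is locally trivial. Tate's pairing then shows that it is trivial.

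For (b), necessity follows from (2.3). For sufficiency, frame $x$ at $p_i$ by the homomorphism $t_{p_i}\mapsto a_i$, $\mathrm{Fr}_{p_i}\mapsto b_i$. We get a functional on $H^1(G_{\Sigma\cup\{p_i\}},M^*)$. By (2.5) it vanishes on the classes with all $\zeta(t_{p_i})=0$. Varying the $b_i$ subtracts $\sum\langle b_i,\zeta(t_{p_i})\rangle$ from it, so we can make it vanish identically.

Tate's pairing now gives a primitive $w$ of $x$. The local classes $x_v-w$ are orthogonal to all global classes of $M^*$. By the Poitou–Tate sequence they come from a global cocycle, which we add to $w$.

The solutions form a torsor under the framed 1-cocycles on $G_\Sigma$. By the Greenberg–Wiles formula [NSW, 8.7.9], these number
$$|H^1(G_\Sigma,M^*)|\,|M|/|H^0(K,M^*)|.\qquad∎$$

### 2.3 Unobstructed local data

Let $G$ be a finite group acting on $\mu_m$, and let $N$ be a normal subgroup acting trivially. A **datum** $\mathbf y$ for $(G,N)$ consists of:

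- a finite set $S$ of places containing those dividing $m\infty$;
- a surjection $\psi:G_S\to G/N$ inducing the Galois action on $\mu_m$;
- lifts $y_v:G_v\to G$ of $\psi$ for $v\in S$.

A **framed lift** of $\mathbf y$ is a lift $\varphi:G_K\to G$ of $\psi$, together with elements $h_v\in N$ such that $\varphi|_{G_v}=y_v^{h_v}$ for $v\in S$.

Let $B_m(G,N)$ be the finite group of cochains $\beta\in C^2(G,\mu_m)$ with $d\beta$ inflated from $G/N$. Put
$$\langle\mathbf y,\beta\rangle=\operatorname{Inv}(\psi^*d\beta;y_v^*\beta).$$
By (2.1), this depends on $y_v$ only up to conjugation by $N$. We call $\mathbf y$ **$m$-unobstructed** if $\langle\mathbf y,\beta\rangle=0$ for every $\beta\in B_m(G,N)$. This holds if $\mathbf y$ has a framed lift unramified outside $S$.

## 3. Sums over primes

In this section, implied constants and the large constant $C$ depend only on the quantities described as bounded.

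**Lemma 3.1.** *Let $E$ have bounded degree, and let $H/E$ be abelian with group $R$ of bounded exponent. Let $Q\ge2$ be at least the product of the rational primes ramified in $H$. Then $|R|\le Q^{O(1)}$. For $x\ge Q^C$, each $r\in R$ is the Frobenius of*
$$\gg\frac{\nu x}{|R|\log x}$$
*primes of degree one with $x/2<|\mathfrak p|\le x$. Here $\nu\gg1/Q$ is the minimum of $1$ and the numbers $(1-\beta_1)\log x$, where $\beta_1$ runs over the real zeros of the zeta functions of the quadratic subfields of $H$.*

*Proof.* Class field theory bounds $|R|$, $D_E$ and all conductors by $Q^{O(1)}$. By Thorner–Zaman [TZ, Theorem 1.4], the number of primes up to $x$ with Frobenius $r$ is
$$|R|^{-1}\big(\operatorname{Li}(x)-\theta\operatorname{Li}(x^{\beta_1})\big)(1+o(1))$$
as $\log x/\log Q\to\infty$. Here $\theta\in\{0,\pm1\}$. If $\theta\neq0$, then $\beta_1$ is a real zero of $\zeta_{E'}$ for some $E'\subseteq H$ with $[E':E]\le2$.

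The expression in the first parentheses is $\int_2^x(1-\theta t^{\beta_1-1})\,dt/\log t+O(1)$. A fixed proportion of this integral comes from $(x/2,x]$.

By Stark [St, Lemma 8], either $1-\beta_1\gg1/\log Q$, or $\beta_1$ is a zero for a quadratic subfield. In the second case the class number formula gives $1-\beta_1\gg1/Q$. The $O(\sqrt x)$ primes of higher degree are negligible. ∎

**Lemma 3.2.** *Let $F$ have bounded degree. Let $\Psi$ be a random class function on $G_F$ with $|\Psi|\le1$, drawn from a finite family. Suppose that each member factors through a nilpotent group $\operatorname{Gal}(M/F)$ of bounded order, and that the product of the rational primes ramified in $M$ is at most $Y$. Set $\Psi(\mathrm{Fr}_{\mathfrak p})=0$ if $\mathfrak p$ ramifies in $M$.*

*Suppose that two independent copies of $\Psi$ share an irreducible constituent with probability at most $\epsilon$. Then, for any $|c_{\mathfrak p}|\le1$,*
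$$\mathbb E\,\Big|\sum_{|\mathfrak p|\le x}c_{\mathfrak p}\Psi(\mathrm{Fr}_{\mathfrak p})\Big|\ll x\big(\epsilon(\log x)^{O(1)}+Y^{O(1)}x^{-1/4}\big)^{1/2}.$$

*Proof.* Expanding into boundedly many irreducible characters, we may assume that $\Psi$ is such a character $\chi$. Extend $\mathfrak p\mapsto\chi(\mathrm{Fr}_{\mathfrak p})$ to a multiplicative function $\lambda_\chi$ supported on squarefree ideals. By Cauchy–Schwarz and positivity, the square of the left side is
$$\ll x\sum_{\mathfrak a}\big|\mathbb E\,\varepsilon_\chi\lambda_\chi(\mathfrak a)\big|^2\exp(-|\mathfrak a|/x)$$
for suitable unimodular $\varepsilon_\chi$. Expand the square. A pair with $\chi=\chi'$ contributes $O(x(\log x)^{O(1)})$ to the sum over $\mathfrak a$.

For $\chi\ne\chi'$, the Dirichlet series of $\lambda_\chi\overline{\lambda_{\chi'}}$ is $L(s,\chi\overline{\chi'})$ times a factor that is holomorphic and $\ll_\delta Y^\delta$ on $\operatorname{Re}s\ge3/4$. Nilpotent groups are monomial, so this $L$-function is a product of nontrivial Hecke $L$-functions. Moving the contour to $\operatorname{Re}s=3/4$ and using the convexity bound gives $O(Y^{O(1)}x^{3/4})$. ∎

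## 4. Abelian layers

Let $N'\subseteq N$ be normal subgroups of a finite group $G$, with $A=N/N'$ abelian and nontrivial. Put $\bar G=G/N'$ and $\Gamma=G/N$. Let $n$ be a multiple of $|N|$, and let $\Gamma$ act on $\mu_{n^7}$.

Choose $\tau_1,\dots,\tau_k\in N$ whose images $a_1,\dots,a_k\in A$ are nonzero and generate $A$. We require each value in this list of images to occur at least three times. In this section, constants depend only on $|G|$, $n$, $k$ and $[K:\mathbb Q]$.

Let $\mathbf y=(S,\psi,(y_v))$ be an $n^5$-unobstructed datum for $(G,N)$ such that $\psi$ induces the Galois action on $\mu_{n^7}$. Let $F\supseteq K(\mu_{n^7})$ be the field cut out by $\psi$. Let $H$ be the maximal abelian extension of $F$ of exponent $n^2$ unramified outside $S$. Put $R=\operatorname{Gal}(H/F)$ and $Q=Q(S)$. Let $X_1,\dots,X_k$ satisfy
$$X_1\ge(Q\log X_k)^C,\qquad X_{i+1}\ge X_i^C,\tag{4.1}$$
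and let $\nu$ be as in Lemma 3.1 with $x=X_1$. Fix a rational prime $\ell$, which will be avoided.

**Proposition 4.1.** *If $C$ is large enough, the reduction of $\mathbf y$ modulo $N'$ has $\gg\prod_i(\nu X_i/\log X_i)$ framed lifts $(z,(h_v))$ to $\bar G$ with the following properties.*

*(a) The map $z$ is surjective. Outside $S$ it ramifies exactly at primes $p_1,\dots,p_k$, which split completely in $F$, do not divide $\ell$, and satisfy $X_i/2<|p_i|\le X_i$.*

*(b) There are lifts $y_{p_i}:G_{p_i}\to\langle\tau_i\rangle$ of $z$, of Scholz type, such that the datum for $(G,N')$ formed by $S\cup\{p_i\}$, $z$, the $y_v^{h_v}$ and the $y_{p_i}$ is $n$-unobstructed.*

In (b), each $h_v\in A$ is lifted to $N$ by a fixed section. The choice of section does not affect the obstruction.

### 4.1 Configurations

By Lemma 3.1, for each $i$ and each $r\in R$ we can choose a set $P_i(r)$ of degree one primes of $F$ with Frobenius $r$ and norm in $(X_i/2,X_i]$, not above $\ell$. We take these sets to have a common size $\asymp\nu X_i/(|R|\log X_i)$ as $r$ varies.

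For such a prime $\mathfrak p$, lying above $p$, choose the decomposition group $G_{\mathfrak p}\subset G_F$ at a place above $\mathfrak p$. It serves as $G_p$.

A **configuration** consists of:

- primes $\mathfrak p_i\in\bigcup_rP_i(r)$;
- a framed lift $z$ to $\bar G$, unramified outside $S\cup\{p_i\}$, with $z(t_{\mathfrak p_i})=a_i$;
- exponents $f_i\in\mathbb Z/n^2$.

Every such $z$ is surjective, since the $a_i$ generate $A$.

Fix a normalized section of $\bar G\to\Gamma$, and let $\operatorname{pr}:\bar G\to A$ be the resulting coordinate. Then $d\operatorname{pr}$ is inflated from $\Gamma$. Framed lifts are the solutions in Lemma 2.1(b) for $x=\psi^*d\operatorname{pr}$ and $x_v=y_v^*\operatorname{pr}$.

Condition (2.5) involves only the Frobenius tuple $(r_i)\in R^k$. Since the $a_i$ generate $A$, it is solvable provided $[x,\zeta]=0$ whenever $\zeta$ vanishes on $G_F$. For such $\zeta$ we have
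$$[x,\zeta]=\langle\mathbf y,\operatorname{pr}\cup\zeta\rangle=0.$$
So the solutions form a coset $\mathcal R\subseteq R^k$ of index at most $|H^1(G_S,A^*)|$.

The count in Lemma 2.1(b) cancels this index. Thus there are $\gg\prod_i(\nu X_i/\log X_i)$ configurations, and $(r_i)$ is uniformly distributed on $\mathcal R$. Each framed lift comes from $O(1)$ configurations.

Call a configuration **Scholz** if $z(\mathrm{Fr}_{\mathfrak p_i}t_{\mathfrak p_i}^{f_i})=1$ for all $i$. In that case, define $y_{p_i}$ by $t_{\mathfrak p_i}\mapsto\tau_i$ and $\mathrm{Fr}_{\mathfrak p_i}t_{\mathfrak p_i}^{f_i}\mapsto1$. For $\beta\in B_n(G,N')$, let $\theta_\beta$ be the pairing of $\beta$ with the datum in (b). Averaging over all configurations, put
$$J(\beta)=\mathbb E\big[\mathbf 1_{\rm Scholz}\,e(\theta_\beta)\big].$$
The proportion of configurations that are Scholz and unobstructed is the mean of $J(\beta)$ over $B_n(G,N')$.

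Call a quantity **negligible** if it is $O(X_1^{-1/12})$. It suffices to prove that, up to negligible errors,
$$J(\beta)\ge0\ \text{ for all }\beta,\qquad J(0)\ge|A|^{-k}.\tag{4.2}$$

Write $\omega=d\beta\in Z^3(\bar G,\mu_n)$. Let $\Delta$ be the invariant alternating trilinear form on $A$ obtained by summing $\omega$ over the permutations of its arguments, with signs. We prove (4.2) in three steps.

1. If $\Delta\ne0$, then $J(\beta)$ is negligible.
2. If $\Delta=0$, then either $J(\beta)$ is negligible, or $\omega$ is cohomologous over $\mu_{n^5}$ to a cocycle linear along $A$.
3. In the linear case, $J(\beta)$ is, up to a negligible error, $|A|^{-k}$ times a sum of terms equal to $0$ or $1$.

### 4.2 Separating the variables

Let $\Lambda_i$ be the free $(\mathbb Z/n^2)[\Gamma]$-module on a generator $\tilde a_i$. Map $\Lambda=\bigoplus\Lambda_i$ onto $A$ by $\tilde a_i\mapsto a_i$. Write this map as $\lambda\mapsto\bar\lambda$, and let $\Lambda_0$ be its kernel.

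Fix $(r_i)\in\mathcal R$, primes $\mathfrak q_i\in P_i(r_i)$, and a framed lift $z_0$ belonging to these primes. Let $U_i$ be the set of pairs $(\mathfrak p_i,u_i)$ such that:

- $\mathfrak p_i\in P_i(r_i)$ does not lie above $q_i$;
- $u_i$ is a cocycle in $\Lambda_i$, framed at $S$ and unramified outside $S\cup\{p_i,q_i\}$;
- $u_i(t_{\mathfrak p_i})=\tilde a_i$ and $u_i(t_{\mathfrak q_i})=-\tilde a_i$.

By Lemma 2.1(b), every such $\mathfrak p_i$ occurs, and all occur equally often. We denote the pair simply by $u_i$. Put $u=\sum u_i$ and $z=\bar uz_0$.

For fixed $u$, the map $z_0\mapsto z$ is a bijection from the framed lifts for $(\mathfrak q_i)$ to those for $(\mathfrak p_i)$. So, up to a negligible error, the average over configurations is an average over $(r_i)$ and $z_0$ of averages over $(u_i)\in\prod U_i$ and $(f_i)$. We estimate these inner averages.

For $i\ne j$ put $L_{ij}=u_j(\mathrm{Fr}_{\mathfrak p_i})\in\Lambda_j$. Let $\Phi:\Lambda_i\times\Lambda_j\to\mu$ be any invariant pairing. Reciprocity for $u_i\cup u_j$, together with (2.3), gives
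$$\Phi(\tilde a_i,L_{ij})-\Phi(L_{ji},\tilde a_j)=\Phi\big(\tilde a_i,u_j(\mathrm{Fr}_{\mathfrak q_i})\big)-\Phi\big(u_i(\mathrm{Fr}_{\mathfrak q_j}),\tilde a_j\big).\tag{4.3}$$
Each term on the right depends on a single variable. Given $u_j(\mathrm{Fr}_{\mathfrak q_i})$ and $u_i(\mathrm{Fr}_{\mathfrak q_j})$, the value $L_{ij}$ determines $L_{ji}$.

At each auxiliary prime, lift the restriction of $z_0$ to a homomorphism $\tilde z_0$ into $\Lambda$. Take it to be unramified at $\mathfrak p_i$ and to send $t_{\mathfrak q_i}$ to $\tilde a_i$. Then
$$L_i:=(u+\tilde z_0)(\mathrm{Fr}_{\mathfrak p_i}t_{\mathfrak p_i}^{f_i})=f_i\tilde a_i+\sum_{j\ne i}L_{ij}+(\text{a function of }u_i).$$
The Scholz condition says that every $L_i$ lies in $\Lambda_0$.

Let $\mathcal K$ be the group of invariant bilinear forms on $\Lambda$ that vanish on $\Lambda\times\Lambda_0$. The characters $\kappa(\tilde a_i,\cdot)$ of $A$ can be prescribed freely. So $|\mathcal K|=|A|^k$, and
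$$\mathbf 1_{\rm Scholz}=|A|^{-k}\sum_{\kappa\in\mathcal K}e\Big(\sum_i\kappa(\tilde a_i,L_i)\Big).\tag{4.4}$$

**Lemma 4.2.** *Let $\Phi$ be a bilinear form on $\Lambda$ that is invariant on $\Lambda_i\times\Lambda_j$ for $i\neq j$. Suppose that $x\mapsto\Phi(x,x)$ is invariant and vanishes on $\Lambda_0$. If $\Phi$ is not alternating, then*
$$\mathbb E\Big[\prod_ig_i(u_i)\;e\Big(\sum_i\Phi(\tilde a_i,L_i)\Big)\Big]$$
*is negligible for all functions with $|g_i|\le1$.*

*Proof.* If $\Phi(\tilde a_i,\tilde a_i)\ne0$, the average over $f_i$ vanishes.

Put $\Phi^+(x,y)=\Phi(x,y)+\Phi(y,x)$, and suppose that it is nonzero on $\Lambda_i\times\Lambda_j$ for some $i>j$. Fix all variables except $u_i$ and $u_j$. By (4.3), the phase is $\Phi^+(\tilde a_i,L_{ij})$ plus functions of one variable. The character $\Psi=e(\Phi^+(\tilde a_i,u_j(\cdot)))$ of $G_F$ ramifies above $p_j$. So two independent copies agree with probability $O(1/|P_j(r_j)|)$. Apply Lemma 3.2 with $x=X_i$ and $Y=QX_j^2$. Since $|P_i(r)|\ge X_i(Q\log X_k)^{-O(1)}$, (4.1) shows that the average is $O(X_1^{-1/3})$.

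Suppose that neither case occurs. Given $i$, choose two further indices $j,l$ with $a_i=a_j=a_l$. The form $\Phi^+$ vanishes on $\Lambda_0\times\Lambda_0$. So for $x,y$ in the group ring,
$$0=\Phi^+(x\tilde a_i-x\tilde a_j,\;y\tilde a_i-y\tilde a_l)=\Phi^+(x\tilde a_i,y\tilde a_i).$$
Hence $\Phi^+=0$. The map $x\mapsto\Phi(x,x)$ is then additive, invariant and zero on each $\tilde a_i$, so it vanishes. ∎

Put $W=\Lambda\rtimes\bar G$, and define $s:W\to\bar G$ by $s(\lambda,g)=\bar\lambda g$. Thus $z=s\circ(u,z_0)$. For $I\subseteq\{1,\dots,k\}$, let $\pi_I$ be the endomorphism of $W$ that kills $\Lambda_i$ for $i\notin I$. The operators
$$\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\pi_{I'}^*$$
are orthogonal idempotents. They split $C^\bullet(W,\mu_{n^2})$ into **$I$-components**. A cochain in the $I$-component vanishes on any subgroup whose $i$th coordinate is zero for some $i\in I$.

**Lemma 4.3.** *For $|I|\ge2$, restriction to $\Lambda\times A$ is injective on the $I$-component of $H^3(W,\mu_{n^2})$.*

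*Proof.* The Hochschild–Serre spectral sequence for $\Lambda\times A\trianglelefteq W$ splits into components. The groups $H^q(\Lambda_i,\mathbb Z/n^2)$ are free over $\mathbb Z/n^2$, so the Künneth formula applies. For $q\le3$, each Künneth summand in the $I$-component of $H^q(\Lambda\times A,\mu_{n^2})$ has a tensor factor $H^1(\Lambda_i,\mathbb Z/n^2)$. This factor is free over $(\mathbb Z/n^2)[\Gamma]$. The summand is therefore induced, and has no higher $\Gamma$-cohomology. ∎

### 4.3 The trilinear case

Suppose $\Delta\ne0$. Then $\Delta$ is nonzero on the $a_i$ at three distinct indices. To ease notation we take these to be $1,2,3$.

Fix the $f_i$ and the remaining $u_j$. Split $U_1\times U_2\times U_3$ into $O(1)$ sets $\mathcal E$, according to the values of $z_0$ and of every $u_j$ at all $\mathrm{Fr}_{\mathfrak p_i}$ and $\mathrm{Fr}_{\mathfrak q_i}$. The Scholz condition is constant on $\mathcal E$, and we may assume that it holds. By (4.3), $\mathcal E$ is defined by conditions on single variables and by prescribed values of $L_{21},L_{31},L_{32}$.

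Write $\theta=\theta_\beta$. Two applications of Cauchy–Schwarz give
$$\big|\mathbb E\,\mathbf 1_{\mathcal E}e(\theta)\big|^4\le\mathbb E_{\mathbf u}\big|\mathbb E_{u_3}\mathbf 1_{\mathbf u}(u_3)e(\theta_{\mathbf u}(u_3))\big|.\tag{4.5}$$
Here $\mathbf u=(u_1,u_1',u_2,u_2')$, the function $\mathbf 1_{\mathbf u}$ indicates that all four resulting triples lie in $\mathcal E$, and $\theta_{\mathbf u}$ is the alternating sum of their values of $\theta$. We may discard the $\mathbf u$ with $p_1=p_1'$ or $p_2=p_2'$, and those with $\mathbf 1_{\mathbf u}=0$.

Take $u_3,u_3'$ in the support of $\mathbf 1_{\mathbf u}$ with $p_3\ne p_3'$. Put $w_i=u_i-u_i'$ for $i=1,2,3$. By the definition of $\mathcal E$, the cocycle $w_i$ vanishes on the decomposition group of every auxiliary prime other than $\mathfrak p_i$ and $\mathfrak p_i'$.

Let $z'$ be the lift belonging to $(u_1',u_2',u_3')$. Put $\rho=(w_1+w_2+w_3,z'):G_K\to W$, and let $\Omega$ be the $\{1,2,3\}$-component of $s^*\omega$. Then $\theta_{\mathbf u}(u_3)-\theta_{\mathbf u}(u_3')$ is the invariant of $\rho^*\Omega$, with respect to the alternating sums of the eight local primitives.

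The $\{1,2,3\}$-component of $H^3(\Lambda\times A,\mu_{n^2})$ is the group of trilinear forms on $\Lambda_1\times\Lambda_2\times\Lambda_3$. So Lemma 4.3 gives
$$\Omega=\Delta(x_3\cup x_1\cup x_2)+d\xi.$$
Here $x_i:W\to\Lambda_i$ is the coordinate cocycle, and $\xi$ lies in the same component as $\Omega$. The first term is linear along $\Lambda_3$. Put $\alpha=\Delta(\cdot,w_1\cup w_2)\in Z^2(G_K,\Lambda_3^*)$.

At each auxiliary prime some $w_i$ vanishes. Flipping that variable cancels the eight primitives in pairs, and $\rho^*\xi$ vanishes there too. At $v\in S$, let $\lambda_v$ be the framing of $w_3$. Pair the eight primitives along the third variable and apply (2.1) and (2.2). Their alternating sum is $\equiv\lambda_v\cup\alpha+\rho^*\xi$. Hence
$$\theta_{\mathbf u}(u_3)-\theta_{\mathbf u}(u_3')=\operatorname{Inv}\big(w_3\cup\alpha;\ \lambda_v\cup\alpha\text{ at }S,\ 0\text{ at the auxiliary primes}\big).\tag{4.6}$$

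The class of $\alpha$ is trivial at each place of $\Sigma=S\cup\{p_1,p_1',p_2,p_2'\}$, because $w_1$ or $w_2$ is. It is unramified elsewhere. As $\Lambda_3^*$ is induced from $\mu_{n^2}$, we have $H^2(K,\Lambda_3^*)=\operatorname{Br}(F)[n^2]$. By the Hasse principle, $\alpha=d\zeta$ for some cochain $\zeta$.

The ramification of $\zeta$ outside $\Sigma$ is a divisor of $F$ modulo $n^2$. Adding Kummer cocycles changes it by arbitrary principal divisors. By Lemma 3.1, $\mathrm{Cl}_F/n^2$ is represented by a fixed set of at most $|R|$ degree one primes outside $S$, of norm less than $X_1/2$. So we may choose $\zeta$, depending only on $\mathbf u$, to be unramified outside $\Sigma$ and the prime below one member $\mathfrak r$ of this set.

Apply (2.4) to (4.6), using an unramified primitive at $\mathfrak r$. Only $\mathfrak p_3$, $\mathfrak p_3'$ and $\mathfrak r$ contribute, and (2.3) evaluates their contributions. Fix $u_3'$ and ignore the $u_3$ with $p_3=p_3'$. We obtain
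$$\theta_{\mathbf u}(u_3)=\text{const}(\mathbf u)+\langle\tilde a_3,\zeta(\mathrm{Fr}_{\mathfrak p_3})\rangle-\langle u_3(\mathrm{Fr}_{\mathfrak r}),\zeta(t_{\mathfrak r})\rangle.$$

Group the $\mathbf u$ according to the $O(|R|)$ values of $(\mathfrak r,\zeta(t_{\mathfrak r}))$. Within a group, the summand in (4.5) is a unimodular constant, times a fixed bounded function of $u_3$, times $\Psi_{\mathbf u}(\mathrm{Fr}_{\mathfrak p_3})$. Here, for $g\in G_F$,
$$\Psi_{\mathbf u}(g)=\mathbf 1\big[u_j(g)=u_j'(g)=L_{3j}\text{ for }j=1,2\big]\;e\big(\langle\tilde a_3,\zeta(g)\rangle\big).$$

Since $d\zeta=\alpha$, the map $(u_1,u_1',u_2,u_2',\zeta)$ is a homomorphism from $G_F$ to a group of bounded order and class at most two. The function $\Psi_{\mathbf u}$ is supported on its center, so it is a class function.

Translation by the commutator $[t_{\mathfrak p_1},t_{\mathfrak p_2}]$ multiplies $\Psi_{\mathbf u}$ by $e(\pm\Delta(a_3,a_1,a_2))\neq1$. Every irreducible constituent of $\Psi_{\mathbf u}$ therefore ramifies at $\mathfrak p_1$. So two independent copies share a constituent with probability $O(1/|P_1(r_1)|)$.

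Apply Lemma 3.2 to each group, with $x=X_3$ and $Y=QX_2^7$. By (4.1), the right side of (4.5) is $O(X_1^{-1/3})$. This completes Step 1.

### 4.4 The bilinear case

Suppose $\Delta=0$. Inflation from $\mathbb Z/n$ to $\mathbb Z/n^2$ kills $H^2$ and $H^3$ with coefficients in $\mathbb Z/n$. By the Künneth formula, the pullback of $\omega$ to $\Lambda$ is therefore detected by $\Delta$. So it is a coboundary.

For $|I|\ge2$, the rest of the $I$-component of $H^3(\Lambda\times A,\mu_{n^2})$ consists of trilinear forms on $\Lambda_i\times\Lambda_j\times A$. These are also detected by $\Delta$. Put $s_i=s\pi_{\{i\}}$ and $s_0=s\pi_\emptyset$. Lemma 4.3 gives
$$s^*\omega=\sum_is_i^*\omega-(k-1)s_0^*\omega+d\xi,\tag{4.7}$$
where $\xi$ vanishes on each $\Lambda_i\rtimes\bar G$. Choose a primitive $\eta_i$ of $\omega$ on each $\Lambda_i$, and regard it as a cochain on $\Lambda$. Then $\eta=\xi|_\Lambda+\sum\eta_i$ is a primitive of $\omega$ on $\Lambda$.

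*A formula for $\theta_\beta$.* For any configuration, define $\tilde\theta(z)$ as the invariant of $z^*\omega$, using the primitives $(y_v^{h_v})^*\beta$ at $S$ and $(u+\tilde z_0)^*\eta$ at all $\mathfrak p_j,\mathfrak q_j$. Define $\tilde\theta(z_i)$ for $z_i=\bar u_iz_0$, and $\tilde\theta(z_0)$, in the same way with $u$ replaced by $u_i$ or by $0$. The primitive defining $\tilde\theta(z_i)$ is unramified at $\mathfrak p_j$ for $j\ne i$, so $\tilde\theta(z_i)$ depends only on $u_i$. Likewise $\tilde\theta(z_0)$ is constant. We claim that
$$\tilde\theta(z)=\sum_i\tilde\theta(z_i)-(k-1)\tilde\theta(z_0).$$

By (4.7), the difference of the two sides is a sum of local invariants. At $v\in S$, formula (2.1) shows that the combination of primitives is $\equiv(u,z_0)^*\xi$, so the local term is zero.

At an auxiliary prime, the local term is pulled back from the following cocycle on $\Lambda\times\Lambda$, written in coordinates $(\lambda,\lambda')$:
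$$(\lambda+\lambda')^*\eta-\sum_i(\lambda_i+\lambda')^*\eta+(k-1)\lambda'^*\eta-(\lambda,\bar\lambda')^*\xi.$$
This cocycle vanishes on $\Lambda\times0$ and on each $\Lambda_i\times\Lambda$. So its alternating form is zero, and (2.3) proves the claim.

For a Scholz configuration, $\theta_\beta$ and $\tilde\theta(z)$ use different primitives only at the $\mathfrak p_i$. Evaluating (2.3) at the pair $(t_{\mathfrak p_i},\mathrm{Fr}_{\mathfrak p_i}t_{\mathfrak p_i}^{f_i})$ gives
$$\theta_\beta=\text{const}+\sum_i\tilde\theta(z_i)-\sum_i\eta^-(\tilde a_i,L_i).\tag{4.8}$$

*Extending $\eta^-$ to a bilinear form.* We have
$$\eta^-(x,y)+\eta^-(x',y)-\eta^-(x+x',y)=\omega(x,x',y)-\omega(x,y,x')+\omega(y,x,x').$$
The right side vanishes if any of $x,x',y$ lies in $\Lambda_0$. So $\eta^-$ is bilinear on $\Lambda\times\Lambda_0$.

For $g\in\bar G$, formula (4.7) gives $g*\eta-\eta\equiv\sum_i(g*\eta_i-\eta_i)$. Put $\delta_i(g)=(g*\eta_i-\eta_i)^-$. This is a crossed homomorphism with values in the alternating forms on $\Lambda_i$. For $g\in A$ it equals $\pm\Delta(g,\cdot,\cdot)=0$, so it factors through $\Gamma$.

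The module of all bilinear forms on $\Lambda_i$ is induced. Hence $\delta_i(g)=g\Phi_i-\Phi_i$ for some bilinear form $\Phi_i$ on $\Lambda_i$.

Since $P_g\omega$ vanishes when one argument lies in $\Lambda_0$, the form $\eta^--\sum\Phi_i$ is invariant on $\Lambda\times\Lambda_0$. As $\Lambda$ is free, it extends to an invariant form on $\Lambda\times\Lambda$. Adding $\sum\Phi_i$ back gives a bilinear form $\Phi_0$ on $\Lambda$ such that
$$\Phi_0=\eta^-\text{ on }\Lambda\times\Lambda_0,\qquad g\Phi_0-\Phi_0=\sum_i\delta_i(g).\tag{4.9}$$

Replace $\eta^-$ by $\Phi_0$ in (4.8) and insert (4.4). Each form $\kappa-\Phi_0$ satisfies the hypotheses of Lemma 4.2. So either the inner average is negligible, or some $\Phi=\Phi_0-\kappa$ is alternating.

*Descent to $A$.* Suppose that $\Phi$ is alternating. It also satisfies (4.9). Subtract from $\eta$ a cocycle whose alternating form is $\Phi$. We obtain a primitive $\eta'$ with
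$$\eta'^-=0\text{ on }\Lambda\times\Lambda_0,\qquad(g*\eta'-\eta')^-=0\text{ for all }g\in\bar G.$$

Give $\mu_{n^4}\times\Lambda$ the product $(c,x)(c',x')=(c+c'+\eta'(x,x'),x+x')$, whose associator is $\pm\omega$. The elements above $\Lambda_0$ commute and associate with everything. They form an abelian group, which splits over $\Lambda_0$ by §2.1. Dividing by a splitting gives a primitive $\eta_A$ of $\omega|_A$, with values in $\mu_{n^4}$, whose pullback to $\Lambda$ is $\equiv\eta'$.

Each $g*\eta_A-\eta_A$ is then a symmetric cocycle on $A$, hence a coboundary over $\mu_{n^5}$. By (HS1), $\omega$ is cohomologous to a linear cocycle over $\mu_{n^5}$. This completes Step 2.

### 4.5 The linear case

Subtracting from $\beta$ a cochain inflated from $\bar G$ does not change $\theta_\beta$. So we may now assume that $\beta\in B_{n^5}(G,N')$ and that $\omega=d\beta$ is linear along $A$. Let $\alpha\in Z^2(\Gamma,A^*)$ be the associated cocycle.

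The pullback $z^*\omega$ vanishes on $G_F$. So for every framed lift $z$ that ramifies outside $S$ only at primes split completely in $F$, we can define
$$\theta^\circ_\beta(z)=\operatorname{Inv}\big(z^*\omega;\ (y_v^{h_v})^*\beta\text{ at }S,\ 0\text{ at the other primes}\big).$$
By (2.3), $y_{p_i}^*\beta$ has invariant zero. Thus $\theta^\circ_\beta=\theta_\beta$ on Scholz configurations.

If two such lifts satisfy $z=xz'$, with $x$ a cocycle in $A$ framed at $S$, then (2.1) and (2.2) give
$$\theta^\circ_\beta(z)-\theta^\circ_\beta(z')=\operatorname{Inv}\big(x\cup\alpha;\ x_v\cup\alpha\text{ at }S,\ 0\text{ elsewhere}\big).\tag{4.10}$$

**Lemma 4.4.** *The mean of $e(\theta^\circ_\beta)$ over all configurations is $0$ or $1$.*

*Proof.* Suppose first that $\alpha$ is nontrivial in $H^2(G_S,A^*)$. Translate $z$ by the framed cocycles on $G_S$. By (4.10) and Lemma 2.1(a), the mean is zero.

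Otherwise $\alpha=d\zeta$ on $G_S$, and $\zeta|_{G_F}$ is a homomorphism factoring through $R$. Compare each $z$ with one fixed framed lift $z'$ whose auxiliary primes lie outside our ranges. By (4.10), (2.4) and (2.3),
$$\theta^\circ_\beta(z)=\text{const}+\sum_i\langle a_i,\zeta(r_i)\rangle.$$
The mean is zero unless this function is constant on $\mathcal R$.

If it is constant, then by the definition of $\mathcal R$ there is a cocycle $\zeta'\in Z^1(G_S,A^*)$ that defines the same character of $R^k$. Since the $a_i$ generate $A$, the cochain $\zeta_0=\zeta-\zeta'$ vanishes on $G_F$. It therefore descends to $\Gamma$, where $d\zeta_0=\alpha$.

By (2.2), $\omega-\operatorname{pr}\cup\alpha$ is inflated from $\Gamma$. Hence $\beta'=\beta+\operatorname{pr}\cup\zeta_0$ lies in $B_{n^5}(G,N)$. The added cochain is inflated from $\bar G$ and vanishes on $A$, so it does not change $\theta^\circ$. As $\mathbf y$ is unobstructed,
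$$\theta^\circ_\beta=\theta^\circ_{\beta'}=\langle\mathbf y,\beta'\rangle=0.\qquad∎$$

By (4.10), $\theta^\circ_\beta(\bar uz_0)$ is a sum of functions of the individual $u_i$. Insert (4.4) into $J(\beta)$. By Lemma 4.2, the forms $\kappa$ that are not alternating contribute negligibly.

An alternating $\kappa\in\mathcal K$ descends to an invariant alternating form on $A$. Choose a cocycle on $A$, with values in $\mu_n$, whose alternating form is $-\kappa$. Its class becomes invariant over $\mu_{n^2}$. By (HS2), this class extends to a cochain $\beta_\kappa$ on $\bar G$ with linear coboundary. By (2.3),
$$\theta^\circ_{\beta_\kappa}(z)=\sum_i\kappa\big(a_i,z(\mathrm{Fr}_{\mathfrak p_i})\big)=\sum_i\kappa(\tilde a_i,L_i).$$
Consequently, up to a negligible error,
$$J(\beta)=|A|^{-k}\sum_{\kappa\text{ alternating}}\mathbb E\,e(\theta^\circ_{\beta+\beta_\kappa}).$$
Each mean is $0$ or $1$ by Lemma 4.4. For $\beta=0$ and $\kappa=0$ it is $1$. This proves (4.2), and with it Proposition 4.1. ∎

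## 5. Solvable groups

Let $T=T_0\supset\dots\supset T_d=1$ be the derived series. Put
$$n_j=|T|^{5^{d-j}},\qquad F=F_0(\mu_{n_0^2}),\qquad G=T\rtimes\operatorname{Gal}(F/K).$$
Cocycles in $T$ are the same as lifts to $G$ of the natural map $\psi:G_K\to\operatorname{Gal}(F/K)$. In this section, "unobstructed" means $n_0$-unobstructed, and $k=3(|T|-1)$.

**Proposition 5.1.** *Let $\mathbf y=(S,\psi,(y_v))$ be an unobstructed datum for $(G,T)$. Put $Q=Q(S)$, and let $\ell\nmid Q$ be a prime. Let $X_1,\dots,X_k$ satisfy (4.1) with $C$ large. Then $\mathbf y$ has*
$$\gg\prod_i\frac{\nu X_i}{\log X_i}$$
*surjective framed lifts whose ramification outside $S$ consists of exactly $k$ primes $p_i$, split completely in $F$, of Scholz type, with $X_i/2<|p_i|\le X_i$.*

*Here $\nu>0$ is the minimum of $1$ and the numbers $(1-\beta_1)\log X_1$, where $\beta_1$ runs over the real zeros for quadratic fields whose discriminant is prime to $\ell$ and at most $4QX_1\cdots X_k$ in absolute value. The constants depend only on $|T|$ and $[F_0:\mathbb Q]$.*

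*Proof.* For $j=1,\dots,d$, apply Proposition 4.1 with $(N,N',n)=(T_{j-1},T_j,n_j)$. Take the $\tau_i$ to list each element of $T_{j-1}\setminus T_j$ three times, and use the next unused $X_i$.

Each application produces $n_j$-unobstructed data. Since $n_j=n_{j+1}^5$, these are valid inputs for the next application. Condition (4.1) persists as primes are added to $S$, provided $C$ is large. All the fields $H$ that occur are unramified at $\ell$.

At $v\in S$, the final framing is the product of the lifted framings from the $d$ steps, and it determines them. The framings at the auxiliary primes have $O(1)$ possibilities. So the counts multiply. ∎

Let $B=B_{n_0}(G,T)$. For $p\notin S_0$ and a local lift $y$ of $\psi$, define a character $o_p(y)$ of $B$ by
$$o_p(y)(\beta)=\operatorname{inv}_p(y^*\beta-b_p),$$
where $b_p$ is an unramified primitive of $\psi^*d\beta$. Adjoining $(p,y)$ to a datum adds $o_p(y)$ to its obstruction.

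Let $\iota:G\to G$ be the projection onto the subgroup $\operatorname{Gal}(F/K)$. Then $\beta-\iota^*\beta$ is a cocycle on $G$, and
$$o_p(y)(\beta)=\operatorname{inv}_py^*(\beta-\iota^*\beta).$$
Put $F'=F(\mu_{n_0|G|})$. From §2.2 we get three facts.

- $o_p(y)=0$ if $y$ is unramified.
- $o_p(y)=0$ if $y$ is of Scholz type and $p$ splits completely in $F'$.
- The set of values of $o_p$ depends only on the Frobenius class of $p$ in $F'/K$.

We remove obstructions by adjoining a few primes, as in Harari's formal lemma [H].

### 5.1 Proof of Theorem 1.3

A global class gives an unobstructed datum. So the obstruction of the datum $(f_v)_{v\in S}$ is a sum of terms $\pm o_p(y)$ with $p\notin S_0$. Its negative is then a sum of fewer than $|B|$ values $o_p(y)$.

For each of these values, apply Lemma 3.1 to $F'$ over the fixed field of the relevant Frobenius element. This realizes the values at distinct primes outside $S$ of norm $Q(S)^{O(1)}$. Adjoining those primes gives an unobstructed datum.

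Now apply Proposition 5.1 with the $X_i$ equal to suitable fixed powers of $Q(S)$. The resulting class ramifies at no more than $|B|+k$ primes outside $S$. This number is bounded in terms of $|T|$ and $[F_0:K]$. ∎

### 5.2 Proof of Theorem 1.1

Constants may now depend on $K$, $T$, $F_0$ and $\mathcal L$. Choose a global class $f_0$ satisfying $\mathcal L$. Let $O$ be the group generated by those values $o_p(y)$, $y\in L_p$, that occur for infinitely many $p$.

Choose a finite set $S_1\supseteq S_0$ such that, outside $S_1$, the class $f_0$ is unramified, hypotheses (a) and (b) hold, and all values $o_p(y)$ with $y\in L_p$ lie in $O$. Then choose a finite set $S_2$, disjoint from $S_1$, such that every element of $O$ has the form $\sum_{p\in S_2}o_p(y_p)$ with $y_p\in L_p$.

By the Landau–Page theorem, for a suitable $c>0$ at most one quadratic field of absolute discriminant at most $X^2$ has a real zero exceeding $1-c/\log X$. If it exists, let $\ell$ be the largest prime dividing its discriminant. Otherwise, let $\ell$ be any prime greater than $X$. In either case $\ell\to\infty$ with $X$.

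Fix a small $\eta>0$. Let $\mathfrak m$ be a squarefree ideal prime to $S_1$, $S_2$ and $\ell$, with $|\mathfrak m|\le X^\eta$. Choose ramified classes $f_p\in L_p$ for $p\mid\mathfrak m$. Together with $f_0$ on $S_1$ and suitable classes on $S_2$, they form an unobstructed datum with $Q\ll X^\eta$.

If $\eta$ is small enough, there are $\gg(\log X)^{k-1}$ tuples $(X_i)$ of powers of $2$ satisfying (4.1), $X_1\ge X^{2\eta}$, and
$$c'X/2<|\mathfrak m|X_1\cdots X_k\le c'X.$$
Here $c'$ is the reciprocal of the product of the norms of the primes in $S_1\cup S_2$. By the choice of $\ell$, we have $\nu\gg1$ for each tuple.

Proposition 5.1 therefore gives $\gg X/(|\mathfrak m|\log X)$ framed lifts in total. Their classes are surjective and lie in $H^1_{\mathcal L}(K,T;X)$, by (a) and (b).

Each class arises from $O(\prod_{p\mid\mathfrak m}|\operatorname{Aut}f_p|)$ framed lifts. It determines $\mathfrak m$ and the $f_p$, because the auxiliary primes have norm greater than $X^\eta$. So the number of classes is
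$$\gg\frac X{\log X}\sum_{|\mathfrak m|\le X^\eta}\ \prod_{p\mid\mathfrak m}\frac{m_p}{|p|}.$$

The $m_p$ are bounded. Restrict $\mathfrak m$ to primes of norm at most $X^{\eta'}$, and drop the bound on $|\mathfrak m|$. The weighted mean of $\log|\mathfrak m|$ is then $O(\eta'\log X)$. For small $\eta'$, Markov's inequality shows that at least half of the weight has $|\mathfrak m|\le X^\eta$. The primes above $\ell$, those in $S_1\cup S_2$, and those with $X^{\eta'}<|p|\le X$ change $\prod(1+m_p/|p|)$ by a bounded factor. The theorem follows. ∎

### 5.3 Proof of Corollary 1.2

Take $L_p=H^1(K_p,T)$ for all $p$. For $p\notin S_0$, a local cocycle is a pair $(\sigma,\tau)$ with $\sigma\in T\psi(\mathrm{Fr}_p)$, $\tau\in T$ and $\sigma\tau\sigma^{-1}=\tau^{|p|}$. Each conjugacy class of $\tau$ fixed by $\mathrm{Fr}_p$ accounts for $|T|$ such pairs, and the other classes for none.

So $m_p$ is the number of nontrivial classes fixed by $\mathrm{Fr}_p$. By Burnside's lemma and the Chebotarev density theorem,
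$$\prod_{|p|\le X}(1+m_p/|p|)\asymp(\log X)^{b(K,T)}.$$

For (ii), let $F_0$ contain the field cut out by $\pi$. If $f$ is surjective, then $x\mapsto f(x)\pi(x)$ is a surjection onto $G$. It ramifies at the same primes as $f$ outside $S_0$. Its field meets $F_0$ only in the given $G/T$-extension, so we may also require disjointness from any fixed field over that extension. Part (i) is the case $T=G$ with $\pi$ trivial. ∎

### 5.4 Proof of Theorem 1.4

The upper bound is proved in [A20] under the $\ell$-torsion conjecture. For the lower bound, fix $\delta>0$.

The power of $Q$ in (4.1) was needed in three places. Each improves under our hypotheses.

1. The $\ell$-torsion conjecture and the divisor bound give $|R|\ll_\delta Q^\delta$.
2. By the Chebotarev theorem under GRH [LO], Lemma 3.1 holds with $\nu=1$ for $x\ge(|R|\log 2Q)^C$. We discard the $O(\log Q)$ primes above $S$.
3. The Lindelöf bound replaces $Y^{O(1)}$ by $O_\delta(Y^\delta)$ in Lemma 3.2.

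Hence Propositions 4.1 and 5.1 hold with $Q$ replaced by $C_\delta Q^\delta$ in (4.1).

Let $T$ be the given permutation group, with trivial action, and let $\tau\in T$ attain $a=a(T)$. For a prime $p\notin S_0$ split completely in $F'$, prescribe a homomorphism of Scholz type with image $\langle\tau\rangle$ at $p$, and the trivial class at $S_0$. This datum is unobstructed.

We obtain a $T$-extension ramified only at $p$ and at $k$ further primes of norm $\ll_\delta|p|^{O(\delta)}$. The associated degree $m$ extension has discriminant of norm $\ll_\delta|p|^{a+O(\delta)}$. Each extension arises from at most $k+1$ primes $p$. Counting these primes and letting $\delta\to0$ gives the lower bound $X^{1/a-o(1)}$. ∎
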